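\documentclass[12pt]{amsart}

\usepackage{amssymb,mathtools,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{question*}{Question}
\newtheorem{maintheorem}{Theorem}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title[]{Locality of the Ising Critical Temperature on Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the critical temperature of the Ising model is a local invariant of infinite transitive graphs that are not one-dimensional. This is the Ising case of Schramm's locality conjecture, and we obtain it with a polynomial rate and absolute constants. The proof tilts the model by an external field, and then removes the tilt at the price of a small change in temperature. It also shows that the critical inverse temperature and the percolation threshold of these graphs are of order one over the degree.
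\end{abstract}

\maketitle

\section{Introduction}

The critical point of a model on an infinite graph is defined by what happens arbitrarily far from the origin. Schramm conjectured that for Bernoulli percolation on transitive graphs it can nevertheless be read, to any precision, from a large finite ball, provided that one-dimensional graphs are excluded \cite{BNP}. Following a series of partial results \cite{BNP,MT,Hut20,CMT}, this was proved by Easo and Hutchcroft \cite{EH}. Versions for site percolation \cite{TN} and for long-range percolation on graphs of polynomial growth \cite{MK} have appeared since.

We prove the corresponding statement for the Ising model. This is the case $q=2$ of the extension of Schramm's conjecture to random-cluster models, which was put forward by Duminil-Copin and Tassion \cite{DT17}. The absence of a locality theorem for the Ising model is also noted by Grimmett and Li \cite{GL}.

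Let $G=(V,E)$ be an infinite, connected, simple, vertex-transitive graph of finite degree $d$, with a root $o$. We call $G$ \emph{one-dimensional} if the volumes of its balls grow linearly, and denote by $\cG$ the class of all such graphs $G$ that are not one-dimensional. Given a finite $\Lambda\subset V$ and $\beta,h\geq0$, the Ising measure on $\{-1,1\}^\Lambda$ is
\begin{align*}
 \nu_{\Lambda,\beta,h}(\sigma)=\frac{1}{Z_\Lambda(\beta,h)}\exp\Big(\beta\sum_{xy\in E,\ x,y\in\Lambda}\sigma_x\sigma_y+h\sum_{x\in\Lambda}\sigma_x\Big).
\end{align*}
As $\Lambda$ increases to $V$, the expectation of $\sigma_o$ increases to a limit $m(\beta,h)$. The \emph{spontaneous magnetization} and the \emph{critical inverse temperature} are
\begin{align*}
 m^*(\beta)=\lim_{h\downarrow0}m(\beta,h),\qquad \beta_c(G)=\inf\{\beta\,:\,m^*(\beta)>0\}.
\end{align*}
Thus $m^*$ is the magnetization of the plus state, and $1-\ee^{-2\beta_c}$ is the threshold of the wired random-cluster model with $q=2$. We add a subscript to $m$ and $m^*$ when the graph needs to be specified. A sequence $G_n$ \emph{converges locally} to $G$ if, for each $R$, the rooted balls of radius $R$ in $G_n$ and $G$ are isomorphic for all large $n$.

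\begin{maintheorem}
\label{thm:main-local}
The Ising critical point is local on $\cG$. More precisely:
\begin{enumerate}
 \item There is an absolute constant $C$ such that if $G,G'\in\cG$ have degree $d$ and isomorphic rooted balls of radius $R\geq2$, then
 \begin{align*}
  |\beta_c(G)-\beta_c(G')|\leq\frac{C}{d}\left(\frac{d\log R}{R}\right)^{1/5}.
 \end{align*}
 \item If $G_n\in\cG$ converge locally to a transitive graph $G$, then $G\in\cG$ and $\beta_c(G_n)\to\beta_c(G)$.
 \item In that case also $m^*_{G_n}(\beta)\to m^*_G(\beta)$ at every continuity point of $m^*_G$.
\end{enumerate}
\end{maintheorem}

One-dimensional graphs have to be excluded: the cylinders $\Z\times\Z/n\Z$ have $\beta_c=\infty$ and converge to $\Z^2$. Half of part (2), namely $\liminf_n\beta_c(G_n)\geq\beta_c(G)$, follows from the finite-size criterion of \cite{DT16}. To our knowledge, the other half was known only for special families. These include slabs in $\Z^k$, by work of Bodineau \cite{Bod} (see also \cite{Sev}); the graphs $\Z^r\times(\Z/2n\Z)^{k-r}$ with $r\geq3$, treated in \cite{DT17} using the infrared bound; and uniformly non-amenable unimodular graphs, by the estimates of Hutchcroft \cite{Hut23}. Our proof does not use locality of percolation. We do not expect the exponent $1/5$ to be optimal.

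\subsection*{Tilting and R\'enyi entropies}
Our strategy resembles one in the work of Golubeva, Pan and Tamuz on asymptotic R\'enyi entropies of random walks \cite{GPT}. They view these entropies as limits of cumulant generating functions. To show that they are positive on lamplighter groups, they tilt the walk exponentially, prove positivity for the tilted walk, and check that undoing the tilt costs less than was gained.

In the Ising model, $\nu_{\Lambda,\beta,h}$ is the exponential tilt of $\nu_{\Lambda,\beta,0}$ by the total spin. Its R\'enyi entropy of order $\alpha\neq1$ is
\begin{align*}
 H_\alpha(\nu_{\Lambda,\beta,h})=\frac{\log Z_\Lambda(\alpha\beta,\alpha h)-\alpha\log Z_\Lambda(\beta,h)}{1-\alpha},
\end{align*}
so that at zero field, raising the order $\alpha$ amounts to raising $\beta$. The tilted magnetization $m(\beta,h)$ is a local quantity for every $h>0$ (Claim~\ref{clm:field}). The difficulty is to undo the tilt, and the next theorem shows that this can be paid for by a small increase in $\beta$.

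\begin{maintheorem}
\label{thm:main-tilt}
There is an absolute constant $C_0$ with the following property. Let $G\in\cG$ have degree $d$, and let $\beta\geq0$, $h\in(0,1/d]$, $\delta>0$ and $\eps\in(0,1]$. If $d\,\delta^2\eps^3\geq C_0h$, then
\begin{align*}
 m^*(\beta+\delta)^2\geq m(\beta,h)^2-\eps.
\end{align*}
\end{maintheorem}

The proof centers on the mixed derivative of $\log Z$ in $\beta$ and $h$. It measures both the response of the magnetization to $\beta$ and the response of the energy to $h$. Suppose that halving the field causes a definite loss of magnetization. For most $\beta$ it changes the energy very little, and this forces the truncated two-point function to be large on a big ball. By isoperimetry, the magnetization then grows quickly with $\beta$, which makes up for the loss.

Both steps rest on an inequality of Lebowitz \cite{Leb}, based on Ginibre's method \cite{Gin}. The first is a quantitative form of Lebowitz's argument that the energy determines the even correlations. The second adapts the lower bound of Lebowitz and Pfister on the surface tension \cite{LPf}. Lowering a field in stages while raising the other parameter by summable amounts is also a feature of \cite{EH}.

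\subsection*{The critical point and the degree}
Theorem~\ref{thm:main-tilt} does not assume that $\beta_c$ is finite, and in fact it determines $\beta_c$ up to an absolute factor. Denote by $p_c(G)$ the threshold of Bernoulli bond percolation.

\begin{maintheorem}
\label{thm:main-degree}
There is an absolute constant $C$ such that every $G\in\cG$ of degree $d$ satisfies
\begin{align*}
 \frac{1}{d-1}\leq p_c(G)\leq2\beta_c(G)\leq\frac{C}{d}.
\end{align*}
\end{maintheorem}

The first two inequalities are standard. That $p_c<1$ on $\cG$ is a theorem of Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY}, with a second proof in \cite{EST}. Bounds away from $1$ that do not depend on the degree appear in \cite{PS,EH}, and the bound $p_c\leq C/d$ was conjectured in \cite[\S7]{EH}. Our constants are ineffective, because they come from the structure theorem of Tessera and Tointon \cite{TT}.

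Lebowitz's inequality uses the symmetry of Ising spins, and our argument does not extend as it stands to the other random-cluster models.
\begin{question*}
Is the critical temperature of the $q$-state Potts model local on $\cG$ for $q\geq3$?
\end{question*}

\section{Preliminaries}

\subsection{The Ising model}
Write $\sigma_A=\prod_{x\in A}\sigma_x$, and in particular $\sigma_e=\sigma_x\sigma_y$ for an edge $e=xy$. Expectations in finite volume are denoted by $\av{\cdot}_\Lambda$, and covariances by $\av{f;g}=\av{fg}-\av{f}\av{g}$. We use the following known results. In (i) and (ii) the volume is finite, and the couplings and fields may vary in space as long as they are non-negative.
\begin{enumerate}[(i)]
 \item (Griffiths; see \cite[Chapter 3]{FV}.) We have $\av{\sigma_A}\geq0$ and $\av{\sigma_A;\sigma_B}\geq0$. Hence $\av{\sigma_A}$ increases with the couplings, the fields and the volume.
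 \item (Griffiths--Hurst--Sherman \cite{GHS}.) For all $x,y,z$ we have $\partial^2\av{\sigma_x}/\partial h_y\partial h_z\leq0$. Equivalently,
 \begin{align*}
  \av{\sigma_z;\sigma_x\sigma_y}\leq\av{\sigma_y}\av{\sigma_z;\sigma_x}+\av{\sigma_x}\av{\sigma_z;\sigma_y}.
 \end{align*}
 \item (Lee--Yang \cite{LY}.) Let $\partial_\Lambda S$ be the set of edges between $S$ and $\Lambda\setminus S$. For $\beta\geq0$, the polynomial $\sum_{S\subseteq\Lambda}\ee^{-2\beta|\partial_\Lambda S|}\prod_{x\in S}z_x$ does not vanish when $|z_x|<1$ for all $x$.
 \item (Comparison with percolation; see \cite[Chapters 1 and 3]{Gri}.) Open each edge of $G$ with probability $p$ and mark each vertex with probability $u$, all independently. Let $\theta(p,u)$ be the probability that the open cluster of $o$ contains a marked vertex. Then
 \begin{align*}
  \theta(\tanh\beta,\tanh h)\leq m(\beta,h)\leq\theta(1-\ee^{-2\beta},1-\ee^{-2h}).
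 \end{align*}
 \item (Mean-field bound \cite[Theorem 2.1]{DT16}; see also \cite{ABF}.) On an infinite transitive graph, $m^*(\beta)^2\geq1-\beta_c^2/\beta^2$ for $\beta>\beta_c$.
\end{enumerate}
Fact (v) is needed only for the rate in Theorem~\ref{thm:main-local}. By (i), the limits $\av{\sigma_A}_{\beta,h}=\lim_{\Lambda\uparrow V}\av{\sigma_A}_{\Lambda}$ exist, are invariant under $\Aut(G)$, and increase with $\beta$ and $h$. Also $m(\beta,h)\geq\tanh h$.

We include the short proof of Lebowitz's inequality \cite{Leb}.
\begin{lemma}
\label{lem:lebowitz}
Let $\av{\cdot}_1$ and $\av{\cdot}_2$ be Ising expectations on the same finite graph, with the same $\beta$ and with fields $h^1_x\geq h^2_x\geq0$. Then for all sets $A,B$,
\begin{align*}
 \av{\sigma_A}_1-\av{\sigma_A}_2\geq\big|\av{\sigma_A\sigma_B}_1\av{\sigma_B}_2-\av{\sigma_B}_1\av{\sigma_A\sigma_B}_2\big|.
\end{align*}
\end{lemma}
\begin{proof}
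Let $\sigma$ and $\sigma'$ be independent samples of the two models, and let $t_x=\sigma_x\sigma'_x$. Given $t$, the law of $\sigma$ is an Ising measure with couplings $\beta(1+t_xt_y)\geq0$ and fields $h^1_x+t_xh^2_x\geq0$. By (i), $\mathbb{E}[\sigma_A\mid t]\geq0$. Therefore
\begin{align*}
 0\leq\mathbb{E}\big[\sigma_A(1-t_A)(1\pm t_B)\big]=\mathbb{E}\big[(\sigma_A-\sigma'_A)(1\pm\sigma_B\sigma'_B)\big].
\end{align*}
Expanding the right-hand side for both signs gives the claim.
\end{proof}

The locality of the tilted model is a standard consequence of the Lee--Yang theorem, in the spirit of \cite{LPe}.
\begin{claim}
\label{clm:field}
If $G$ and $G'$ have isomorphic rooted balls of radius $R$, then for all $\beta\geq0$ and $h>0$,
\begin{align*}
 |m_G(\beta,h)-m_{G'}(\beta,h)|\leq4\ee^{-2hR}.
\end{align*}
\end{claim}
\begin{proof}
Let $\Lambda$ be a finite set containing the ball of radius $R$. Write the polynomial in (iii) as $P+z_oQ$, where $P$ and $Q$ do not involve $z_o$. By (iii), the function $w=Q/P$ is holomorphic in the open unit polydisc and satisfies $|w|\leq1$ there.

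Consider a monomial whose variables are indexed by exactly the set $T\subseteq\Lambda\setminus\{o\}$. Its coefficient in the Taylor series of $w$ can be computed after setting $z_x=0$ for $x\notin T$. Then $P$ and $Q$ factor over the connected components of $T\cup\{o\}$, and the factors of the components not containing $o$ cancel in $w$. So the coefficient vanishes unless $T\cup\{o\}$ is connected, and it depends only on the edges that meet $T\cup\{o\}$. Hence the terms of degree less than $R$ are determined by the ball of radius $R$.

Now set all the variables equal to $z$, and let $w'$ be the corresponding function for a finite subset of $G'$ containing the ball of radius $R$. By the Schwarz lemma, $|w(z)-w'(z)|\leq2|z|^R$. For $z=\ee^{-2h}$ we have $\av{\sigma_o}_\Lambda=(1-zw)/(1+zw)$, and the map $u\mapsto(1-u)/(1+u)$ is $2$-Lipschitz on $[0,\infty)$. The claim follows by letting both volumes increase.
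\end{proof}

\subsection{Transitive graphs}
Denote by $|x|$ the distance from $o$ to $x$, by $B(r)$ the set $\{x:|x|\leq r\}$, and by $v(r)$ its size. For $A\subset V$, let $\partial A$ be the set of edges with exactly one endpoint in $A$.

The graph $G$ is \emph{unimodular} if $|\Stab_x y|=|\Stab_y x|$ for all vertices $x,y$, where the stabilizers are taken in $\Aut(G)$. It suffices to check this for adjacent $x,y$. In a unimodular graph, every $\Aut(G)$-invariant function $F\colon V\times V\to[0,\infty]$ satisfies the mass transport principle $\sum_xF(o,x)=\sum_xF(x,o)$. See \cite[\S8.2]{LyP} for these facts.

The following is contained in \cite[Corollary 2.4]{TT}.
\begin{theorem}[Tessera--Tointon]
\label{thm:TT}
There are absolute integer constants $r_0$ and $J$ with the following property. Suppose that $G$ is connected, locally finite and transitive, and that $v(r)\leq r^2v(1)$ for some $r\geq r_0$. Then $\Aut(G)$ has a finitely generated quotient that has a nilpotent subgroup of index at most $J$, in which the image of every vertex stabilizer is finite, and whose Cayley graphs are quasi-isometric to $G$.
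\end{theorem}

We need it only through the next consequence.
\begin{lemma}
\label{lem:growth}
There is an absolute constant $c_0\in(0,1]$ such that $v(r)\geq c_0dr^2$ for every $G\in\cG$ and every integer $r\geq1$.
\end{lemma}
\begin{proof}
If $v(r)>r^2v(1)$ for all $r\geq r_0$, then the bound holds with the constant $r_0^{-2}$. Otherwise Theorem~\ref{thm:TT} applies. Since $G$ is not one-dimensional, the nilpotent subgroup is not virtually cyclic, and so it maps onto $\Z^2$. Hence there is a subgroup $\Gamma\leq\Aut(G)$ of index at most $J$ and a surjective homomorphism $\varphi\colon\Gamma\to\Z^2$ that vanishes on vertex stabilizers.

Choose a connected set $T\ni o$ that contains exactly one vertex from each $\Gamma$-orbit, so that $|T|\leq J$. Define $F\colon V\to\Z^2$ by $F(\gamma x)=\varphi(\gamma)$ for $\gamma\in\Gamma$ and $x\in T$. The increments of $F$ along directed edges are $\Gamma$-invariant, take finitely many values, and span $\R^2$. Choose two increments $u_1,u_2$ that maximize $|\det(u_1,u_2)|$. By Cramer's rule, every increment has coordinates in $[-1,1]$ in the basis $u_1,u_2$.

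Every vertex lies in a translate $\gamma T$, which is connected, meets every orbit, and on which $F$ is constant. So from every vertex there is a path of length at most $J$ along which $F$ increases by $u_1$, and likewise for $u_2$. Thus for $0\leq i,j\leq k$ there is a vertex in $B(6kJ)$ at which $F=3iu_1+3ju_2$. The balls of radius one around these vertices are disjoint, since their images under $F$ are. Hence $v(6kJ+1)\geq(k+1)^2d$ for all $k\geq0$, which gives $v(r)\geq dr^2/(36J^2)$.
\end{proof}

We turn this into an isoperimetric inequality by the argument of Coulhon and Saloff-Coste \cite{CSC}.
\begin{lemma}
\label{lem:iso}
Let $G\in\cG$, let $A\subset V$ be finite, and set $c_1=c_0/12$.
\begin{enumerate}
 \item If $G$ is unimodular and $B(\rho)\subseteq A$ for some real $\rho\geq0$, then $|\partial A|\geq c_1d\rho$.
 \item If $G$ is not unimodular, then $|\partial A|\geq|A|$.
\end{enumerate}
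\end{lemma}
\begin{proof}
(1) If $|A|\leq d$ then $\rho<1$, and $|\partial A|\geq|A|(d+1-|A|)\geq d$. So assume that $|A|>d$. Then $|A|\geq c_0d\rho^2/4$, by Lemma~\ref{lem:growth} if $\rho\geq1$ and trivially otherwise. Let $s=(2|A|/(c_0d))^{1/2}\geq1$ and $r=\lceil s\rceil$, so that $v(r)\geq2|A|$.

From each vertex $x$, choose a uniform point within distance $r$ of $x$ and follow a uniform geodesic to it, waiting at the endpoint until time $r$. By mass transport, for each time $j$ and each vertex $y$, the expected number of these paths that are at $y$ at time $j$ is one. A path started in $A$ ends outside $A$ with probability at least $1/2$. If it does, then at some time $j<r$ it is at a vertex of $A$ incident to $\partial A$. Hence $|A|/2\leq r|\partial A|$, and
\begin{align*}
 |\partial A|\geq\frac{|A|}{4s}=\frac{\sqrt{c_0d|A|}}{4\sqrt2}\geq\frac{c_0d\rho}{8\sqrt2}\geq c_1d\rho.
\end{align*}

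(2) There is a directed edge $(x,y)$ for which $k=|\Stab_xy|$ exceeds $k'=|\Stab_yx|$. In its $\Aut(G)$-orbit, every vertex has $k$ outgoing edges and $k'$ incoming ones. So at least $(k-k')|A|\geq|A|$ of these edges leave $A$.
\end{proof}

\section{Proofs}

\subsection{Removing the tilt}
Fix $G\in\cG$. For $\beta\geq0$ and $h>0$, define
\begin{align*}
 \tau_{\beta,h}(x)&=\av{\sigma_o;\sigma_x}_{\beta,h},\\
 a(\beta,h)&=\sum_{e\in E}\av{\sigma_o;\sigma_e}_{\beta,h},\\
 D(\beta,h)&=\sum_{y\sim o}\big(\av{\sigma_o\sigma_y}_{\beta,2h}-\av{\sigma_o\sigma_y}_{\beta,h}\big).
\end{align*}
All the terms are non-negative by (i). The quantity $a$ is the mixed derivative described in the introduction, and $D$ is the change in the energy at $o$ when the field is doubled. We first justify the differentiation formulas that we need in infinite volume.

\begin{lemma}
\label{lem:derivatives}
Let $h>0$, $\beta\geq0$ and $\delta>0$.
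\begin{enumerate}
 \item We have $\int_\beta^{\beta+\delta}a(b,h)\,\mathrm{d}b\leq1$ and
 \begin{align*}
  \int_\beta^{\beta+\delta}\frac{a(b,h)}{m(b,h)}\,\mathrm{d}b\leq\log\frac{m(\beta+\delta,h)}{m(\beta,h)}.
 \end{align*}
 \item We have $m(\beta,2h)\leq2m(\beta,h)$ and
 \begin{align*}
  \frac{m(\beta,2h)-m(\beta,h)}{h}\leq\sum_x\tau_{\beta,h}(x)\leq\frac1h.
 \end{align*}
 \item If $G$ is unimodular, then $D(\beta,h)=2\int_h^{2h}a(\beta,s)\,\mathrm{d}s$.
\end{enumerate}
\end{lemma}
\begin{proof}
In finite volume, $\partial_\beta\av{\sigma_o}_\Lambda=\sum_{e\subseteq\Lambda}\av{\sigma_o;\sigma_e}_\Lambda$. The terms are non-negative and converge as $\Lambda\uparrow V$. Part (1) follows from Fatou's lemma, after integrating this identity either as it is or divided by $\av{\sigma_o}_\Lambda$.

For derivatives in $h$ we need to control the tails. By (ii), $\av{\sigma_x}_\Lambda$ is concave in $h$, and it vanishes at $h=0$. So its derivative $\sum_{z\in\Lambda}\av{\sigma_x;\sigma_z}_\Lambda$ is at most $1/h$. Next let $x\in W\subseteq\Lambda$, keep the field equal to $h$ on $W$, and set it equal to $s\in[0,h]$ on $\Lambda\setminus W$. The expectation of $\sigma_x$ is concave in $s$. By (i) it is at least $\av{\sigma_x}_W$ at $s=0$, and at most $m(\beta,h)$ at $s=h$. Its derivative at $s=h$ therefore satisfies
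\begin{align*}
 \sum_{z\in\Lambda\setminus W}\av{\sigma_x;\sigma_z}_\Lambda\leq\frac{m(\beta,h)-\av{\sigma_x}_W}{h}.
\end{align*}
The right-hand side does not depend on $\Lambda$, and tends to zero as $W\uparrow V$. By (ii) we also have $\av{\sigma_z;\sigma_x\sigma_y}_\Lambda\leq\av{\sigma_z;\sigma_x}_\Lambda+\av{\sigma_z;\sigma_y}_\Lambda$. Consequently, if $A$ is a vertex or an edge, then
\begin{align}
\label{eq:hderiv}
 \frac2h\geq\partial_h\av{\sigma_A}_\Lambda=\sum_{z\in\Lambda}\av{\sigma_z;\sigma_A}_\Lambda\longrightarrow\sum_{z\in V}\av{\sigma_z;\sigma_A}_{\beta,h}\quad\text{as }\Lambda\uparrow V.
\end{align}

The inequalities of part (2) hold in finite volume by concavity, and they pass to the limit by \eqref{eq:hderiv}. Finally, \eqref{eq:hderiv} and bounded convergence give
\begin{align*}
 D(\beta,h)=\int_h^{2h}\sum_{z}F_s(o,z)\,\mathrm{d}s,\quad\text{where }F_s(x,z)=\sum_{y\sim x}\av{\sigma_z;\sigma_x\sigma_y}_{\beta,s}.
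\end{align*}
If $G$ is unimodular then $\sum_zF_s(o,z)=\sum_xF_s(x,o)=2a(\beta,s)$, which proves (3).
\end{proof}

The next two lemmas are our two applications of Lebowitz's inequality. The first shows that if doubling the field changes the magnetization but hardly changes the energy, then $\tau$ is large on a big ball.

\begin{lemma}
\label{lem:ball}
For all $\beta\geq0$, $h>0$ and $x\in V$,
\begin{align*}
 \tau_{\beta,h}(x)\geq m(\beta,2h)^2-m(\beta,h)^2-\frac{|x|\,D(\beta,h)}{m(\beta,2h)^2}.
\end{align*}
\end{lemma}
\begin{proof}
Write $m_1=m(\beta,2h)$ and $D=D(\beta,h)$, and let
\begin{align*}
 g_1(x)=\av{\sigma_o\sigma_x}_{\beta,2h},\qquad g_2(x)=\av{\sigma_o\sigma_x}_{\beta,h},\qquad f=g_2/g_1.
\end{align*}
By (i), $g_1\geq m_1^2>0$ and $f\geq0$. Given an edge $yz$, apply Lemma~\ref{lem:lebowitz} with $\sigma_A=\sigma_y\sigma_z$ and $\sigma_B=\sigma_o\sigma_y$, and let $\Lambda\uparrow V$. This yields
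\begin{align*}
 |g_1(z)g_2(y)-g_1(y)g_2(z)|\leq\av{\sigma_y\sigma_z}_{\beta,2h}-\av{\sigma_y\sigma_z}_{\beta,h}\leq D,
\end{align*}
where the last inequality holds because every edge is the image of an edge at $o$ under an automorphism. Hence $|f(y)-f(z)|\leq D/m_1^4$. Since $f(o)=1$, summing along a geodesic gives $f(x)\geq1-|x|D/m_1^4$. Thus
\begin{align*}
 g_2(x)\geq m_1^2f(x)\geq m_1^2-|x|D/m_1^2,
\end{align*}
and the lemma follows by subtracting $m(\beta,h)^2$.
\end{proof}

The second shows that the magnetization grows with $\beta$ at a rate controlled by the level sets of $\tau$. These sets are finite, by Lemma~\ref{lem:derivatives}(2).

\begin{lemma}
\label{lem:gradient}
For all $\beta\geq0$ and $h>0$,
\begin{align*}
 \frac{a(\beta,h)}{m(\beta,h)}\geq\sum_{xy\in E}|\tau_{\beta,h}(x)-\tau_{\beta,h}(y)|=\int_0^\infty\big|\partial\{\tau_{\beta,h}>t\}\big|\,\mathrm{d}t.
\end{align*}
\end{lemma}
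\begin{proof}
Apply Lemma~\ref{lem:lebowitz} in a finite volume $\Lambda$, with $A=\{x,y\}$ and $B=\{x\}$. Let the second model have field $h$ everywhere, and let the first differ from it only by an additional field $s>0$ at $o$. Dividing by $s$ and letting $s\downarrow0$ gives
\begin{align*}
 \av{\sigma_o;\sigma_x\sigma_y}_\Lambda\geq\big|\av{\sigma_o;\sigma_y}_\Lambda\av{\sigma_x}_\Lambda-\av{\sigma_o;\sigma_x}_\Lambda\av{\sigma_y}_\Lambda\big|.
\end{align*}
As $\Lambda\uparrow V$, both $\av{\sigma_x}_\Lambda$ and $\av{\sigma_y}_\Lambda$ tend to $m(\beta,h)$. Summing over edges proves the inequality. The equality holds because an edge $xy$ belongs to $\partial\{\tau_{\beta,h}>t\}$ for an interval of values of $t$ of length $|\tau_{\beta,h}(x)-\tau_{\beta,h}(y)|$.
\end{proof}

Together, these lemmas bound the cost of halving the field.

\begin{proposition}
\label{prop:halving}
Let $\beta\geq0$, $h\in(0,1/d]$, $\delta>0$ and $\eps\in(0,1]$, and suppose that $d\,\delta^2\eps^3\geq32h/c_1$. Then
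\begin{align*}
 m(\beta+\delta,h)^2\geq m(\beta,2h)^2-\eps.
\end{align*}
\end{proposition}
\begin{proof}
Assume that the conclusion fails, and let $I=[\beta,\beta+\delta]$. Since $m$ is increasing in its first argument,
\begin{align}
\label{eq:deficit}
 m(b,2h)^2-m(b,h)^2>\eps\quad\text{for all }b\in I.
\end{align}
Moreover $m(\beta+\delta,h)\leq m(\beta,2h)\leq2m(\beta,h)$, by Lemma~\ref{lem:derivatives}(2). So Lemma~\ref{lem:derivatives}(1) gives
\begin{align}
\label{eq:budget}
 \int_I\frac{a(b,h)}{m(b,h)}\,\mathrm{d}b\leq\log2.
\end{align}
We will show that this integral is at least $1$, which is a contradiction.

Suppose first that $G$ is unimodular. By parts (3) and (1) of Lemma~\ref{lem:derivatives},
\begin{align*}
 \int_ID(b,h)\,\mathrm{d}b=2\int_h^{2h}\int_Ia(b,s)\,\mathrm{d}b\,\mathrm{d}s\leq2h.
\end{align*}
Hence the set $I'$ of those $b\in I$ for which $D(b,h)\leq4h/\delta$ has measure at least $\delta/2$. Fix $b\in I'$. By \eqref{eq:deficit} we have $m(b,2h)^2>\eps$, and so Lemma~\ref{lem:ball} shows that
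\begin{align*}
 \tau_{b,h}(x)\geq\eps-\frac{4h|x|}{\delta\eps}\geq\frac\eps2\quad\text{whenever }|x|\leq\rho:=\frac{\eps^2\delta}{8h}.
\end{align*}
For $0<t<\eps/2$, the finite set $\{\tau_{b,h}>t\}$ thus contains $B(\rho)$. By Lemmas~\ref{lem:gradient} and~\ref{lem:iso}(1), $a(b,h)/m(b,h)\geq(\eps/2)c_1d\rho$. The integral in \eqref{eq:budget} is therefore at least
\begin{align*}
 \frac\delta2\cdot\frac\eps2\cdot c_1d\cdot\frac{\eps^2\delta}{8h}=\frac{c_1d\,\delta^2\eps^3}{32h}\geq1.
\end{align*}

Suppose next that $G$ is not unimodular. By \eqref{eq:deficit}, $m(b,2h)-m(b,h)\geq\eps/2$ for all $b\in I$. Lemmas~\ref{lem:gradient}, \ref{lem:iso}(2) and~\ref{lem:derivatives}(2) then give
\begin{align*}
 \frac{a(b,h)}{m(b,h)}\geq\int_0^\infty|\{\tau_{b,h}>t\}|\,\mathrm{d}t=\sum_x\tau_{b,h}(x)\geq\frac{\eps}{2h}.
\end{align*}
Since $\eps\leq1$, $c_1\leq1$ and $h\leq1/d$, the hypothesis implies that $\delta^2\eps^2\geq32h/d\geq32h^2$. So the integral in \eqref{eq:budget} is at least $\delta\eps/(2h)\geq1$ in this case too.
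\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-tilt}]
Let $C_0=7^5\cdot32/c_1$. For $k\geq1$, set
\begin{align*}
 h_k=2^{-k}h,\qquad\delta_k=2^{-k/5}\delta/7,\qquad\eps_k=2^{-k/5}\eps/7.
\end{align*}
Then $d\,\delta_k^2\eps_k^3\geq32h_k/c_1$. Since $\sum_{k\geq1}2^{-k/5}<7$, we also have $\sum_k\delta_k<\delta$ and $\sum_k\eps_k<\eps$. Applying Proposition~\ref{prop:halving} successively for $k=1,\ldots,n$ gives
\begin{align*}
 m(\beta+\delta,h_n)^2\geq m(\beta+\delta_1+\cdots+\delta_n,h_n)^2\geq m(\beta,h)^2-\eps.
\end{align*}
The theorem follows by letting $n\to\infty$.
\end{proof}

\subsection{The critical point and the degree}
To apply Theorem~\ref{thm:main-tilt} we need a starting point at which the magnetization is bounded below.

\begin{claim}
\label{clm:start}
For every $G\in\cG$ of degree $d$, $m(16/d,1/d)\geq1/32$.
\end{claim}
\begin{proof}
We use that $\tanh x\geq x/2$ on $[0,1]$. If $d<16$, the claim follows from $m(\beta,h)\geq\tanh h$. If $d\geq16$, then by (iv) it suffices to bound $\theta(8/d,1/(2d))$ from below.

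Explore the open cluster of $o$ one vertex at a time. As long as fewer than $d/2$ vertices have been found, the current vertex has at least $d/2$ unexamined edges leading to new vertices. The probability that at most one of the first $\lceil d/2\rceil$ of them is open is at most $\ee^{-4}+4.25\,\ee^{-3.5}<1/4$. So until it has found $d/2$ vertices, the exploration dominates a branching process in which each individual has two children with probability $3/4$ and none otherwise. This process survives with probability $2/3$. Hence
\begin{align*}
 \theta\Big(\frac8d,\frac1{2d}\Big)\geq\frac23\Big(1-\Big(1-\frac1{2d}\Big)^{d/2}\Big)\geq\frac23\big(1-\ee^{-1/4}\big)>\frac1{32}.
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-degree}]
The bound $p_c\geq1/(d-1)$ follows by counting self-avoiding paths. Letting $h\downarrow0$ in (iv) shows that $m^*(\beta)$ is at most the probability that $o$ lies in an infinite cluster at parameter $1-\ee^{-2\beta}$. Hence $p_c\leq1-\ee^{-2\beta_c}\leq2\beta_c$.

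For the last inequality, apply Theorem~\ref{thm:main-tilt} with
\begin{align*}
 \beta=16/d,\qquad h=1/d,\qquad\eps=2^{-11},\qquad\delta=(C_0\eps^{-3})^{1/2}/d.
\end{align*}
By Claim~\ref{clm:start}, $m^*(\beta+\delta)^2\geq2^{-10}-2^{-11}>0$. So $\beta_c\leq\beta+\delta$, which is an absolute constant divided by $d$.
\end{proof}

\subsection{Locality}
It remains to combine the locality of the tilted model with the cost of removing the tilt.

\begin{proof}[Proof of Theorem~\ref{thm:main-local}]
We begin with part (1). Let $K=\max\{32,(512C_0)^{1/5}\}$, and set
\begin{align*}
 h=\frac{\log R}{R},\qquad t=K(dh)^{1/5}.
\end{align*}
By symmetry, it suffices to show that $\beta_c(G')\leq\beta_c(G)+Ct/d$ for an absolute constant $C$. If $t>1$, this follows from Theorem~\ref{thm:main-degree}. So assume that $t\leq1$, in which case $h\leq1/d$.

Let $\beta=(1+t)\beta_c(G)$. By (v),
\begin{align*}
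 m_G(\beta,h)^2\geq m^*_G(\beta)^2\geq1-(1+t)^{-2}\geq t/2.
\end{align*}
By Claim~\ref{clm:field}, the squares of $m_G(\beta,h)$ and $m_{G'}(\beta,h)$ differ by at most $8\ee^{-2hR}=8/R^2$. Since $t\geq Kh^{1/5}\geq32/R^2$, it follows that $m_{G'}(\beta,h)^2\geq t/4$.

Now take $\delta=t/d$ and $\eps=t/8$. Then $d\,\delta^2\eps^3=K^5h/512\geq C_0h$, and Theorem~\ref{thm:main-tilt} gives $m^*_{G'}(\beta+\delta)^2\geq t/8>0$. Hence
\begin{align*}
 \beta_c(G')\leq\beta_c(G)+t\beta_c(G)+t/d.
\end{align*}
Bounding $\beta_c(G)$ in the middle term by Theorem~\ref{thm:main-degree} completes the proof of (1).

For part (2), note that $G_n$ and $G$ have the same degree $d$ for all large $n$. The bound of Lemma~\ref{lem:growth} passes to the local limit, so $G\in\cG$. Convergence of the critical points then follows from (1).

For part (3), the case $\beta=0$ is trivial, so fix $0<\delta<\beta$ and $\eps\in(0,1]$. Choose $h\in(0,1/d]$ with $C_0h\leq d\,\delta^2\eps^3$. By Claim~\ref{clm:field}, for all large $n$ we have $|m_{G_n}(b,h)^2-m_G(b,h)^2|\leq\eps$ for every $b\geq0$. Applying Theorem~\ref{thm:main-tilt} once to $G_n$ and once to $G$, we obtain
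\begin{align*}
 m^*_{G_n}(\beta)^2&\geq m_{G_n}(\beta-\delta,h)^2-\eps\geq m^*_G(\beta-\delta)^2-2\eps,\\
 m^*_{G_n}(\beta)^2&\leq m_G(\beta,h)^2+\eps\leq m^*_G(\beta+\delta)^2+2\eps.
\end{align*}
If $m^*_G$ is continuous at $\beta$, the claim follows by letting $\delta$ and $\eps$ tend to zero.
\end{proof}

\end{document}
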